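# Homological mirror symmetry for K-theoretic Coulomb branches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove homological mirror symmetry for the K-theoretic Coulomb branch $X$ of a gauge theory $(G,N)$, whenever $\pi_1(G)$ is torsion free and $X$ is smooth for generic masses. The A-side is the fully wrapped Fukaya category of the affine variety $X$. The B-side is an explicit noncommutative crepant resolution of the massless Coulomb branch of the same theory.

## 1. Introduction

### 1.1. Background and main results

Let $G$ be a connected complex reductive group of rank $n$, with maximal torus $T$ and Weyl group $W$, and let $N$ be a representation. Braverman, Finkelberg and Nakajima [BFN] attach two affine varieties of dimension $2n$ to this pair. They are the additive Coulomb branch $M(G,N)\to\mathfrak t/W$ and the K-theoretic Coulomb branch, which lies over $T/W$. The variety $M(G,0)$ is the universal centralizer of $G^\vee$ [BFM], and its mirror is known.

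**Theorem 1.1** (Jin [J]). *If $G^\vee$ is adjoint, the partially wrapped Fukaya category of $M(G,0)$ is equivalent to $\mathrm{Coh}(T/W)$.*

Jin asks for mirror theorems for other Coulomb branches. Webster [We1] asks how his noncommutative resolutions are related to Fukaya categories of K-theoretic Coulomb branches. The latter varieties are birational to $(T\times T^\vee)/W$, and they are expected to be self-mirror. We prove this, with a noncommutative resolution on the B-side.

Give each irreducible summand of $N$ a *mass* in $(0,1)$. We assume that the masses and $1$ are linearly independent over $\mathbb Q$. Let $X$ be the K-theoretic Coulomb branch whose flavour parameters are the exponentials $e^{2\pi i m}$ of the masses, and let $X_0$ be the massless one. We write $\mathcal W(X;\mathsf b)$ for the split-closed derived wrapped Fukaya category over $\mathbb C$ of the Stein manifold $X$, with background class $\mathsf b\in H^2(X;\mathbb Z/2)$.

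**Theorem 1.2.** *Assume that $\pi_1(G)$ is torsion free and $X$ is smooth. There is a class $\mathsf b$, equal to zero if $N=0$, such that*
$$\mathcal W(X;\mathsf b)\simeq \mathrm{Perf}(B),$$
*where $B$ is the algebra defined in Subsection 2.3. Moreover, $B$ is a noncommutative crepant resolution of $X_0$. If $X_0$ is smooth, then $\mathcal W(X;\mathsf b)\simeq\mathrm{Coh}(X_0)$.*

Smoothness can be checked on the local models of Subsection 2.1. It holds in the following cases:

- pure gauge theories, and abelian theories with unimodular weights;
- ADE quiver theories with any dimension vector and any framing at minuscule vertices;
- framed cyclic quiver theories, including the Jordan quiver;
- $Sp(2n)$ with any number of fundamental flavours.

In the last three cases the local models are built from universal centralizers and from generalized affine Grassmannian slices with zero or minuscule highest weight. These are smooth [BFN2, MW].

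The local models are additive Coulomb branches, and the following result about them is the key to generation.

**Proposition 1.3** (cf. Proposition 3.3). *Every local model of $X$ of positive dimension has vanishing fully wrapped Fukaya category.*

### 1.2. Example of $G=SL_2(\mathbb C)$ and idea of proof

For $G=SL_2$ and $N=0$,
$$X=\operatorname{Spec}\ \mathbb C\big[z^{\pm1},y^{\pm1},(y-1)/(z^2-1)\big]^{W},$$
where $W$ inverts $z$ and $y$. The discriminant is $z=\pm1$. It cuts the quotient of the circle $|z|=1$ into one chamber. A Lagrangian plane obtained by fixing $\arg z$ and $\arg y$ generates $\mathcal W(X)$, and is mirror to a rank two bundle on $X$. Each fundamental flavour adds one chamber and one generator.

In general, the roots and weights cut $\mathfrak t_{\mathbb R}$ into chambers, and each chamber carries such a plane. The proof has three steps.

First, we compactify each local model as an orbifold with normal crossing boundary. This bounds the degrees of Reeb chords from above. A circle action makes the category periodic, so the category vanishes.

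Second, we construct a Kähler potential that is flat away from the discriminant and splits along each of its strata. Every cocore other than the planes then comes from a local model, so the planes generate.

Third, we wrap the planes without meeting the discriminant. Their Floer algebra lies in degree zero and is generated by wall-crossings. Relations in ranks one and two identify it with $B$.

### 1.3. Related works and future directions

The abelian case goes back to Gammage, McBreen and Webster [GMW]. Jin and Yun [JY] prove a mirror theorem for affine Toda systems. Conditionally on a hyperkähler rotation conjecture, they deduce one for multiplicative universal centralizers, which corresponds to the matterless case. Hu and Shende [HS2] treat full rank sink-recurrent cluster varieties. Their result may overlap with ours when $X$ is such a variety.

For quiver theories, Aganagic, Danilenko, Li, Shende and Zhou [ADLSZ] embed cylindrical KLRW algebras into Fukaya–Seidel categories of K-theoretic Coulomb branches with a superpotential, and they conjecture generation. Our planes are analogues of theirs. Our use of the discriminant is close to theirs and to [Kr].

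Several other ideas are borrowed:

- The algebra $B$ is the K-theoretic form of Webster's presentation [We1].
- Wrapping Hamiltonians adapted to walls appear in [J].
- Our compactification is modelled on Bălibanu's [Ba]. Its smoothness is proved by a Poisson argument in the spirit of [Ka].
- The boundary coordinates in Subsection 3.2 are of the kind used in [FP], and grading shifts from circle actions go back to [Se].
- The link between wrapped categories and crepant resolutions is due to Pomerleano [Po].

We do not treat singular $X$, and we do not compare $B$ with commutative resolutions of a singular $X_0$. We neither use nor reprove Theorem 1.1, whose A-side is a sector for a different symplectic form.

### 1.4. Organization

Section 2 contains the definitions and the cited results. Section 3 treats the local models, and Section 4 proves generation. Section 5 computes the Floer groups. Section 6 states two main propositions and deduces Theorem 1.2 from them. They are proved in Section 7.

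## 2. Definitions of $X$ and of the mirror algebra

### 2.1. Walls and local models

Put $\Lambda=X_*(T)$, $\Lambda^*=X^*(T)$, $\widehat W=\Lambda\rtimes W$ and $\Gamma=\Lambda^*\rtimes\widehat W$. We use coordinates $\xi\in\mathfrak t$ and $\zeta\in\mathfrak t^*$, and set
$$e^\mu=\exp(2\pi i\mu(\xi)),\qquad y^\lambda=\exp(2\pi i\lambda(\zeta)),\qquad R=\mathbb C[T].$$
Fix a rational $W$-invariant inner product. Since $\pi_1(G)$ is torsion free, coroots are primitive and point stabilizers in $\widehat W$ are generated by reflections.

Let $\varphi_i$ be the nonzero weights of $N$, listed with multiplicity, and let $m_i$ be their masses. The *root walls* in $\mathfrak t$ are the hyperplanes $\alpha(\xi)\in\mathbb Z$. The *weight walls* are the hyperplanes $\varphi_i(\xi)+m_i\in\mathbb Z$. Let $\Delta$ be the union of all walls. A *flat* is a nonempty intersection of walls, and $\mathfrak t$ itself counts as a flat. A *chamber* is a component of $\mathfrak t_{\mathbb R}\setminus\Delta$.

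The ring $\mathbb C[X]$ embeds in the $W$-invariants of $\mathbb C(T)[\Lambda]$. It is finitely generated, and it is free over $R^W$. It is therefore determined in codimension one on $T/W$, where it has the following description (see [BFN, §§4–6], [BFM], and for K-theory [Te, ADLSZ, DK, We2]).

**(C1)** Away from $\Delta$, $X$ is $((\mathfrak t\setminus\Delta)\times\mathfrak t^*)/\Gamma$.

**(C2)** At a generic point of a weight wall $\{f=0\}$, with weight $\varphi$ of multiplicity $d$, the functions are the sums $\sum a_\lambda y^\lambda$ with $a_\lambda$ divisible by $f^{\,d\max(0,-\varphi(\lambda))}$.

**(C3)** At a generic point of a root wall $\{f=0\}$, the functions are the reflection invariants in $\mathcal O[\Lambda][(y^{\alpha^\vee}-1)/f]$.

Since $X$ is smooth, in (C2) we have $d=1$ and $\varphi$ is primitive. By these descriptions, $\sum d\xi_j\wedge d\zeta_j$ extends to a symplectic form on $X$. Its top power $\Omega$ defines our gradings.

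A massless additive branch in which no weight is proportional to a root has the same description over $\mathfrak t/W$, with walls $\alpha=0$ and $\varphi_i=0$. It carries a $\mathbb C^\times$-action that scales $\xi$ and fixes $y$.

Let $F$ be a flat. The roots and weights whose walls contain $F$ define a pair $(G_F,N_F)$. Let $Z_F\subset T$ be the subtorus whose Lie algebra is the direction $F^\parallel$ of $F$. The *local model* along $F$ is
$$M_F=M(G_F/Z_F,N_F).$$
Split $\xi$ and $\zeta$ orthogonally into parts $\perp$ and $\parallel$. By (C1)–(C3), these coordinates give a local biholomorphism
$$M_F\times F\times(F^\parallel)^*\dashrightarrow X,\tag{2.1}$$
defined off the walls not containing $F$.

Over a small ball centred at a generic point of $F$, the map (2.1) is a covering. Its deck group is a lattice, acting by translations on the last factor and through a finite group on $M_F$. The $\mathbb C^\times$-action contracts the base of $M_F$, so $M_F$ is smooth.

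### 2.2. Monopole elements

Let $\mathcal A$ be the ring of an additive or K-theoretic branch, and let $S$ be $\mathbb C[\mathfrak t]$ or $R$ accordingly. The *support* of an element is the set of exponents of $y$ occurring in it. For dominant $\lambda$, a *monopole element of type $\lambda$* is one whose support contains $\lambda$, lies in $\operatorname{conv}(W\lambda)$, and is congruent to $\lambda$ modulo coroots. We use the following statement from [BFN, §6].

**(M)** The coefficients of $y^\lambda$ in these elements, together with $0$, form the module $S^{W_\lambda}E_\lambda$, where
$$E_\lambda=\prod_i\varphi_i^{\max(0,-\varphi_i(\lambda))}\prod_{\alpha>0}\alpha^{-\alpha(\lambda)}.$$
In K-theory the linear factors are replaced by Euler classes. Lifts of bases of these modules form a basis of $\mathcal A$.

Note that $E_\lambda$ is multiplicative on each of the finitely many cones into which the $\varphi_i$ cut the dominant cone.

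### 2.3. The algebra $B$

Let $\kappa$ be a variable, $\mathbb K=\operatorname{Frac}R[\kappa^{\pm1}]$ and $\mathbb D=\mathbb K\rtimes\widehat W$. Translations commute with $\mathbb K$ and are written $y^\lambda$.

Define a category $B_\kappa$ whose objects are the chambers. Its morphism spaces $B_\kappa(a,b)\subset\mathbb D$ are generated under sums and products by the following elements.

1. $R[\kappa^{\pm1}]\subset B_\kappa(a,a)$, and $w\in B_\kappa(a,wa)$ for $w\in\widehat W$.
2. If $a,b$ are adjacent across a weight wall and $\varphi_i$ increases from $a$ to $b$: the elements $1-\kappa e^{\varphi_i}\in B_\kappa(a,b)$ and $1\in B_\kappa(b,a)$.
3. If $a,b$ are adjacent across a root wall with reflection $s\in\widehat W$: the element $(1-e^\alpha)^{-1}(1-s)\in B_\kappa(a,b)$.

There are finitely many orbits of chambers. Taking one chamber from each orbit turns $B_\kappa$ into an algebra, and we put $B=B_\kappa/(\kappa-1)$.

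### 2.4. Wrapped Fukaya categories

We use the following results.

**(W1)** The category of a Weinstein manifold is generated by cocores [CDGG, GPS2]. It is homologically smooth, and Calabi–Yau of dimension half the real dimension [GPS2, Ga].

**(W2)** For a Weinstein subdomain with Weinstein complement, Viterbo restriction is the quotient by the cocores of the complement. It sends the remaining cocores to cocores, and it is compatible with composition [GPS2, §11.1; Sy; HS1].

**(W3)** The category is invariant under Liouville deformation, and isotopic branes are isomorphic. Inclusions of sectors induce functors. So does multiplication by a cotangent fibre of a disc [GPS1, GPS2].

**(W4)** Morphisms are computed by $\varinjlim HF(L^w,L')$ over positive wrappings of $L$. A positive isotopy of infinite duration whose contact Hamiltonian is bounded below by a positive constant is cofinal [GPS1, §3].

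A *Stein sublevel* is a regular sublevel set of an exhausting strictly plurisubharmonic (psh) function.

**Lemma 2.1.** *Let $K$ be a Stein sublevel in a smooth affine variety $Y$. Then $\mathcal W(K)$ is a quotient of $\mathcal W(Y)$. It equals $\mathcal W(Y)$ if $K$ contains a sufficiently large fixed compact set.*

*Proof.* Take a potential on $Y$ with compact critical set, and a sublevel $K''$ of it containing $K$ and the critical set in its interior. Nested Stein sublevels are sublevels of a single potential, obtained as a regularized maximum. So (W2) gives the first claim.

Suppose that $K$ contains in its interior a sublevel $K'$ of the first potential beyond the critical set. The composite $\mathcal W(K'')\to\mathcal W(K)\to\mathcal W(K')$ is an equivalence. Hence the first quotient has zero kernel. ∎

## 3. The local models

Let $M=\operatorname{Spec}\mathcal A$ be a local model of positive dimension. In this section, $G,N,W,n$ refer to its own gauge theory.

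### 3.1. A compactification

For a rational dominant weight $u$, let $d_u(f)$ be the maximum of $u$ on the support of $f$. Let $\operatorname{gr}_u\mathcal A\subset\mathbb C(\mathfrak t)[\Lambda]$ be the ring of initial forms $\bar f$. It is finitely generated by (M).

Suppose that $\lambda$ is dominant and $W_\lambda\subset W_u$. The face of $\operatorname{conv}(W\lambda)$ on which $u$ is maximal is $\operatorname{conv}(W_u\lambda)$. Every positive root not orthogonal to $u$ is positive on this face. Hence:

$(\dagger)$ The stabilizer of each point of the face lies in $W_u$, and the faces belonging to distinct conjugates of $u$ are disjoint.

**Lemma 3.1.** *If $f$ is a monopole element of type $\lambda$ and $W_\lambda\subset W_u$, then $C=(\operatorname{gr}_u\mathcal A)[\bar f^{-1}]$ is smooth.*

*Proof.* If $u$ is $W$-invariant, then $\operatorname{gr}_u\mathcal A=\mathcal A$. Otherwise we use induction on the number of roots.

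*Step 1: $C$ is smooth over every noncentral $\xi$.* Complete the base at $\xi$. Then $\mathcal A$ becomes the ring $\mathcal A'$ of the smaller theory $(Z_G(\xi),N^\xi)$, which is again smooth. The function $d_u$ becomes $\max_{w\in W}d_{wu}$.

By (M), $\bar f$ is a combination of initial forms of monopole elements $f'$ of $\mathcal A'$. The type of each $f'$ lies on the face belonging to some conjugate $u'$ of $u$. By $(\dagger)$, $u'$ is unique, is dominant for $Z_G(\xi)$, and is fixed by the stabilizer of that type. Only conjugates of $u'$ under the smaller Weyl group attain the maximum on the support of $f'$. Thus
$$\max_{w\in W} d_{wu}(gf'^k)=d_{u'}(gf'^k)\qquad\text{for any } g \text{ and } k\gg0.$$
Inverting $\bar f'$ therefore gives the base completion of $(\operatorname{gr}_{u'}\mathcal A')[\bar f'^{-1}]$, which is regular by induction.

*Step 2: the singular locus is empty.* The bracket $\{\mu,y^\lambda\}=\mu(\lambda)y^\lambda$ makes $C$ a Poisson algebra. Let $v$ be the projection of $u$ to the span of the roots, viewed as a linear function on $\mathfrak t$. The ring $C$ is graded by $u$ and by the invariant weight $u-v$, so it is stable under $\{v,\cdot\}$.

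The radical ideal $I$ of the singular locus is stable under all derivations. Suppose that $I\neq C$. The element $v$ is a root of $\prod_w(x-wv)$. The lower coefficients of this polynomial vanish on the centre, so they lie in $I$ by Step 1.

Hence $C[v]$ is a finite Poisson extension of $C$, and the radical of $IC[v]$ is a proper Poisson ideal containing $v$. This ideal contains $\{v,\bar f\}=v(\lambda)\bar f$. But $v(\lambda)>0$ and $\bar f$ is a unit, a contradiction. ∎

**Proposition 3.2.** *There is a smooth projective orbifold $\overline M\supset M$ with simple normal crossing boundary $\bigcup D_i$, to which the $\mathbb C^\times$-action extends. Some divisor $\sum c_iD_i$ with all $c_i>0$ is ample, and $\Omega$ has a pole along every $D_i$.*

*Proof.* Let $u_1,\dots,u_r$ be integral multiples of the fundamental weights. Let $u_{r+1},\dots,u_k$ be a basis of the characters of $G$ together with its negative. Put $d_i=d_{u_i}$, and let $d_0$ be the degree for the $\mathbb C^\times$-action. Form the Rees algebra
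$$\mathcal R=\bigoplus_{a\in\mathbb Z^{k+1}}\{f:\ d_i(f)\le a_i\text{ for all }i\}\,t^a.$$
By (M), it is finitely generated and free over $\mathbb C[t_0,\dots,t_k]$, and its degree zero part is $\mathbb C$.

Choose a generic character $c$ with positive entries, such that $c_i=u_i(\lambda_c)$ for $1\le i\le r$ and some regular dominant $\lambda_c$. Let $\overline M$ be the quotient of the $c$-semistable locus by $(\mathbb C^\times)^{k+1}$. Genericity makes the stabilizers finite. So $\overline M$ is projective, and $\sum c_iD_i$ is ample, where $D_i=\{t_i=0\}$.

Take a semistable point at which $t_i=0$ exactly for $i\in I$. Some $ft^{jc}$ is nonzero there, with $f$ a homogeneous monopole element of some type $\lambda$. Then $u_i(\lambda)\le jc_i$ for all $i\geq1$, with equality for $i\in I$.

Let $i\in I\cap[1,r]$. Modulo the centre, $j\lambda_c-\lambda$ is a nonnegative combination of the simple coroots other than $\alpha_i^\vee$. Hence $\alpha_i(\lambda)>0$. It follows that $W_\lambda\subset W_u$ for $u=\sum_{i\in I\cap[1,r]}u_i$.

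The remaining $d_i$ come from gradings. Thus, near our point, the fibre of the flat map $(t_0,\dots,t_k)$ is the variety of Lemma 3.1. This map is therefore smooth on the semistable locus, so $\overline M$ is smooth with normal crossing boundary.

Finally, $D_i$ is a toric valuation in $y$ for $i\ge1$, so $\Omega$ has a simple pole along it. Since $\Omega$ has weight $n$, its pole along $D_0$ has order $n+1$. ∎

### 3.2. Vanishing

**Proposition 3.3.** *For every background class, $\mathcal W(M)=0$.*

*Proof.* *Step 1: a Liouville domain with corners.* Choose $S^1$-invariant metrics such that $\ell_i=-\log\|t_i\|\ge1$ and $\sum c_i\,dd^c\ell_i$ is a Kähler form on $\overline M$. For small $\delta>0$, the function $\sum(c_i\ell_i-\delta\log\ell_i)$ is a strictly psh exhaustion of $M$. Its Liouville form is
$$\vartheta=\sum\mu_i\,d^c\ell_i,\qquad \mu_i=c_i-\delta\rho_i,\qquad\rho_i=1/\ell_i .$$

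Take the real oriented blow-up of the $D_i$, with the $\rho_i$ as boundary defining functions. It has charts $(\rho_i,\theta_i,w)$, where $\theta_i$ is the argument of a local equation of $D_i$. The orbifold groups act freely on the interior, hence on the angles, so this is a compact manifold with corners.

The equation of $D_i$ is flat in $\rho_i$, and $d^c\ell_i+d\theta_i$ is smooth on $\overline M$. Therefore $\vartheta$ extends smoothly, and $d\vartheta$ is nondegenerate up to the boundary. Modulo terms flat in $\rho_i$, the form $\vartheta$ is invariant under $\partial_{\theta_i}$, and $\vartheta(-\partial_{\theta_i})=\mu_i$. So, modulo such terms, $-\partial_{\theta_i}$ is the Hamiltonian field of $\mu_i$. The Liouville field points outward.

Round the corners by
$$\Sigma_\tau=\Big\{\sum g(\rho_i/\tau)=1\Big\},$$
where $g$ is convex, $g(0)>1$ and $g=0$ on $[1,\infty)$. The Reeb field of $\Sigma_\tau$ is
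$$-\sum b_i(\rho)\,\partial_{\theta_i}+O(\tau^\infty).$$
Here the $b_i$ are nonnegative and bounded, and their derivatives are polynomially bounded in $1/\tau$.

*Step 2: a degree bound.* Fix a time $T_1$. As $\tau\to0$, the linearized Reeb flow for time $T_1$ agrees up to $O(\tau^\infty)$ with that of the first term. In the coordinate frame, the latter is a linear path of unipotent shears. It changes the phase of any Lagrangian plane by an amount bounded independently of $T_1$ and $\tau$.

Let $p_i\geq1$ be the pole orders of $\Omega$. Relative to the coordinate frame, the phase of $\Omega$ is $-\sum(p_i-1)\theta_i$ plus a bounded function. The first term does not decrease along the flow. So the phase of a plane drops by at most a uniform constant during time $T_1$.

Degrees of chords are negative phase changes, in units of $\pi$, up to a bounded error. Let $\epsilon>0$. Taking $T_1$ large and then $\tau$ small, we obtain, for each cylindrical Lagrangian disc $L$,
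$$HF^j(L^{t},L)=0\qquad\text{for } j>\epsilon t+C_L,\tag{3.1}$$
where $L^t$ is the Reeb wrapping for time $t$.

*Step 3: periodicity.* The circle preserves $\vartheta$ and $\Sigma_\tau$, and its moment map is bounded independently of $\tau$. So there is $T_0$, independent of $\tau$, such that one full turn in either direction, combined with Reeb time $T_0$, is a positive isotopy. A full turn shifts gradings by $\pm2n$.

For the appropriate direction, the continuation element of $k$ turns is thus a class in $HF^{2nk}(L^{kT_0},L)$ that becomes an isomorphism in $\mathcal W(M)$. Choose $\epsilon<2n/T_0$. By (3.1), this class vanishes for large $k$. Hence $L=0$, and (W1) finishes the proof. ∎

## 4. A Weinstein structure on $X$

### 4.1. Norms along the fibres

Consider holomorphic functions, defined over open subsets of the base, that are Laurent polynomials in $y$. Such a function has *radius $r$* if its support lies in the ball of radius $r$. Call $\nu\ge0$ a *$\delta$-norm* if the following hold locally uniformly over the base:

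- $\log|f|\le2\pi(1+\delta)r\nu+O(1)$ for each $f$ of radius $r$;
- $2\pi\nu\le(1+\delta)\max_j r_j^{-1}\log^+|f_j|+O(1)$ for finitely many $f_j$ of radii $r_j>0$.

Any two $\delta$-norms agree up to a factor $(1+\delta)^2$ and a bounded error.

The variety $X$ and each $M_F$ carry smooth positive psh $\delta$-norms
$$\nu=\frac1{2\pi}\log\sum_j(1+|f_j|^2)^{1/2r_j}.$$
To see this, subdivide the cones of Subsection 2.2 into narrow rational cones. For each of them, choose finitely many monopole elements whose leading terms generate over $S^W$ those of all types in the cone. By (M), an element of type $\lambda$ is then, modulo lower types, an $S^W$-combination of products of the $f_j$ with total radius at most $(1+\delta)|\lambda|$. Induction on $\lambda$ gives the first inequality, and the second is clear. We may make the list invariant under any of the finite symmetry groups below.

In the chart (2.1), put
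$$\nu_F^2=\nu_{M_F}^2+|\operatorname{Im}\zeta^\parallel|^2 .$$
This is a $\delta'$-norm on $X$, with $\delta'\to0$ as $\delta\to0$. The first inequality follows from Cauchy–Schwarz. For the second, use finitely many products $f_j^ky^{\lambda}$ with $\lambda$ parallel to $F$.

### 4.2. The Kähler potential

Choose a $\widehat W$-invariant Morse function $\eta$ on $\mathfrak t_{\mathbb R}$ such that
$$\eta(x)=\eta(\mathrm{pr}_Fx)+\operatorname{dist}(x,F)^2\qquad\text{near every flat }F.\tag{4.1}$$
It is constructed by induction on the dimension of the flats: extend it generically over each flat, and then use (4.1). The conditions for nested flats are compatible by Pythagoras. We arrange that distinct critical orbits have distinct values.

We use the following regularized maximum. Let $g$ be smooth and convex, zero exactly on $(-\infty,-\sigma]$, with $g(0)=1$. Define $\operatorname{Max}(a_j)$ as the solution $m$ of $\sum g(a_j-m)=1$. This function is smooth, convex and monotone. It commutes with adding a constant, and it ignores arguments more than $\sigma$ below the largest one. We choose $g$ and $\eta$ locally definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$ [DM].

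**Proposition 4.1.** *Choose $\varepsilon$, then $r$, then $\hbar$ sufficiently small. For a suitable norm $\nu$ on $X$, there are strictly psh functions $\Phi_s$, $0\le s\le1$, on $\{|\operatorname{Im}\xi|<2,\ \hbar\nu<2\}$ with the following properties.*

*(a) $\Phi_s=|\operatorname{Im}\xi|^2+s\varepsilon\eta(\operatorname{Re}\xi)+\hbar^2\nu^2+O(r^2)$.*

*(b) At distance more than $r$ from $\Delta$, this holds without error, with $\nu$ replaced by $|\operatorname{Im}\zeta|$.*

*(c) Near each point there is a flat $F$, within distance $r$ of $\xi$, such that in (2.1)*
$$\Phi_s=\Phi^\perp+|\operatorname{Im}\xi^\parallel|^2+\hbar^2|\operatorname{Im}\zeta^\parallel|^2+s\varepsilon\,\eta|_F(\operatorname{Re}\xi^\parallel),$$
*where $\Phi^\perp$ is a function on an open subset of $M_F$. This formula also holds over a ball, of radius independent of $r$, about any real point of $F$ that lies on no smaller flat.*

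*(d) At every critical point, $\hbar\nu<r$.*

*Proof.* Choose $0=r_0\ll r_1\ll\dots\ll r_n\ll r$, and put
$$b_F=\tfrac14\big(r_{\operatorname{codim}F}^2-\operatorname{dist}(\xi,F)^2\big).$$
Call $F$ *relevant* at $\xi$ if $b_F>\max_{F'}b_{F'}-r_1^2/40$.

The relevant flats at a point are nested, since otherwise their intersection would have a much larger $b$. For the same reason, if $F$ is relevant at $\xi$, then $\xi$ is at distance at least $r_1/2$ from every wall not containing $F$.

The function $|\operatorname{Im}\xi^\perp|^2+s\varepsilon|\operatorname{Re}\xi^\perp|^2+b_F$ descends to a continuous psh function on the base of $M_F$, which is an affine space. On a large ball, approximate it uniformly by a strictly psh polynomial $q_F$ that is affine in $s$. Where $F$ is relevant, set
$$\psi_F=q_F+\hbar^2\nu_F^2+|\operatorname{Im}\xi^\parallel|^2+s\varepsilon\,\eta|_F(\operatorname{Re}\xi^\parallel).$$
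Make all choices equivariantly under $\widehat W$ and the deck groups, and take $q_{\mathfrak t}=0$. Each $\psi_F$ is strictly psh. By (4.1) and the comparison of norms,
$$\psi_F=|\operatorname{Im}\xi|^2+s\varepsilon\eta+\hbar^2\nu^2+b_F+\text{error}.$$
The error is much smaller than $r_1^2$ once the approximations are good and $\hbar$ is small.

Define $\Phi_s=\operatorname{Max}_F\psi_F$, taken over the relevant flats, with $\sigma\ll r_1^2$. A term is ignored before its flat ceases to be relevant, so $\Phi_s$ is smooth. Properties (a) and (b) follow. Every $\psi_{F'}$ with $F'\supset F$ splits along $F$ as in (c), and so does their $\operatorname{Max}$. This proves (c).

Suppose that (d) fails for arbitrarily small $\hbar$. The family is definable, so there is a definable path of critical points with $\hbar\nu\geq r$, parametrized by small $\hbar$, along which $s$ is monotone. The critical value is bounded. Its derivative is
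$$\partial_\hbar\Phi+s'\,\partial_s\Phi\ \ge\ r^2/(2\hbar)-C|s'|,$$
which is not integrable at $0$. This is a contradiction. ∎

By (c) and (d), critical points have $|\operatorname{Im}\xi|\le r$, and their values are $O(\varepsilon)$. Hence the sets $\{\Phi_s\le1\}$ form a family of Liouville domains.

They are Stein sublevels: take the maximum of $\Phi_s$ with a steep affine function of $|\operatorname{Im}\xi|^2+\hbar^2\nu^2$, and smooth it. If the inner product was chosen small enough, they contain any given compact set for small $\hbar$. By Lemma 2.1, they compute $\mathcal W(X)$.

### 4.3. Generation

Let $q=(x,\theta)\in\mathfrak t_{\mathbb R}\oplus\mathfrak t_{\mathbb R}^*$, with $x$ at distance more than $r$ from the walls. Put
$$L_q=\{\operatorname{Re}(\xi,\zeta)=q\}.$$
This is a cylindrical Lagrangian disc for $\Phi_0$. If $x$ is a critical point of $\eta$, it is one for every $\Phi_s$.

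**Proposition 4.2.** *Fix $\theta$. For any background class, the objects $L_{(x,\theta)}$ generate $\mathcal W(X)$, where $x$ runs over the local maxima of $\eta$ in the chambers.*

*Proof.* Use $\Phi_1$. By Proposition 4.1, each of its critical points lies within distance $r$ of a critical point $x$ of $\eta$, and its value is $\varepsilon\eta(x)+O(r^2)$.

Fix $x$, and let $F$ be the smallest flat containing it. Take $\delta_1>0$ small but independent of $r$, and consider
$$K^\pm=\{\Phi_1\le\varepsilon\eta(x)\pm\delta_1\}.$$
The handles of $K^+\setminus K^-$ lie over the ball in (c).

Near $x$, add to $\varepsilon\eta|_F$ a very small Morse function on the torus of angles $\operatorname{Re}\zeta^\parallel$, with a unique local maximum, placed at $\theta$. Call the sum $\beta$. Near the critical points of $\beta$, perturb $\Phi^\perp$ to a generic Morse function.

A handle of index $2n$ must lie over a local maximum of $\beta$. Its cocore is
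$$D\times\{\operatorname{Re}(\xi^\parallel,\zeta^\parallel)=(x,\theta)\},$$
where $D$ is a cocore of a sublevel $K^\perp$ of $\Phi^\perp$. As before, $K^\perp$ is a Stein sublevel in $M_F$.

If $F=\mathfrak t$, this cocore is $L_{(x,\theta)}$. Otherwise, deform $\beta$ to be constant on a small disc $U$ about its maximum. The boundary of $K^+$ stays regular, and the cocore stays cylindrical. The part of $K^+$ over $U$ now completes to a subsector $\widehat K^\perp\times T^*U$, in which the cocore is $D$ times a cotangent fibre. By Proposition 3.3 and Lemma 2.1, $\mathcal W(K^\perp)=0$. By (W3), the cocore is zero in $\mathcal W(K^+)$.

Thus the kernel of $\mathcal W(K^+)\to\mathcal W(K^-)$ is either zero or generated by $L_{(x,\theta)}$. Induction over the critical values, using (W2), proves the claim for $\Phi_1$. Deforming to $s=0$ preserves these Lagrangians. ∎

## 5. The wrapping Hamiltonians and the Floer groups

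From now on we use $\Phi_0$. Give $E=\mathfrak t_{\mathbb R}\oplus\mathfrak t^*_{\mathbb R}$ the metric $|x|^2+\hbar^2|\theta|^2$. Write points of $V=\mathfrak t\oplus\mathfrak t^*$ as $q-ip$. At distance more than $r$ from $\Delta$ we have $\Phi_0=|p|^2$, so there our domain is the unit disc bundle of $T^*E$ modulo $\Gamma$.

### 5.1. Choices of wrapping Hamiltonians

We first choose base points, $\widehat W$-equivariantly. In each face of codimension one or two of a chamber, choose an interior point $z$. In each adjacent chamber, choose a point within a small distance $d$ of $z$. In codimension one, take these to be $z\pm d\cdot(\text{unit normal})$. Add the local maxima of $\eta$ in the chambers.

Fix $\theta$ with $\alpha^\vee(\theta)\notin\mathbb Z$ for all roots. Let $Q\subset E$ be the product of this set of points with $W\theta+\Lambda^*$.

Let $h_0(p)$ be a radial function that equals $|p|^2/2$ near $0$, has positive definite Hessian for $|p|<1/2$, and is affine in $|p|$ beyond that.

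We also need a $W$-invariant smooth convex function $h_1$, which is an increasing affine function of a norm for $|p|\ge1/2$. For each root or weight $\varphi$, we require
$$\varphi(\nabla h_1(p))=0\qquad\text{whenever }|\varphi(p)|\text{ is sufficiently small}.\tag{5.1}$$

To construct it, apply $\operatorname{Max}$ to the functions $(1+\delta_F)|\mathrm{pr}_Fp|$. Here $F$ runs over the intersections of the hyperplanes $\ker\varphi\subset E$, and the $\delta_F$ are small and increase rapidly with codimension. Near $\ker\varphi$, only subspaces contained in it contribute. Take the norm whose unit ball is $\{\operatorname{Max}\le1\}$, and compose it with a convex function that vanishes near zero.

For $h=th_0+uh_1$, with $0\le t\le1$ and $u\ge0$, put
$$L(q,h)=\{q+\nabla h(p)-ip\}.$$
These are cylindrical wrappings of $L_q$. By (W4), they are cofinal as $u\to\infty$.

They all stay a fixed distance from $\Delta$. Indeed, if $\varphi(p)$ is small, then $\varphi(\nabla h)$ is small by (5.1), so the real part is far from the walls of $\varphi$. We choose $r$ smaller than this distance.

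Let $h,h'$ have generic parameters $t>t'$ and $u\ge u'$. The intersections of $L(q,h)$ with $L(q',h')$ in $X$ correspond to the $\gamma\in\Gamma$ for which $\gamma q'-q$ lies in the image of $\nabla(h-h')$. There is one transverse point $[q,\gamma q']$ for each such $\gamma$. It has degree zero because $h-h'$ is convex.

Its action is the Legendre transform of $h-h'$ at the *displacement* $\gamma q'-q$. The action of the output of a product is at most the sum of the actions of the inputs.

### 5.2. The filtration by walls

Let $H$ be an orbit of weight walls. By (C2), its preimage in $X$ has two components, along which $y^\lambda$ has order $0$ and $\varphi(\lambda)$ respectively. Let $E_H$ be the second one.

We weight each holomorphic disc by $\prod\kappa_H^{\,\text{disc}\cdot E_H}$, with variables $\kappa_H$. Let $A$ be the resulting wrapped cohomology category on the objects $L_q$, $q\in Q$. It lies in degree zero. Specializing $\kappa_H=\pm1$ gives the cohomology of these objects in $\mathcal W(X;\mathsf b)$, where $\mathsf b=\sum_{\kappa_H=-1}[E_H]$.

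The *length* $\ell$ of $[q,q']$ is the number of walls separating $q$ and $q'$.

**Proposition 5.1.** *The category $A$ is filtered by length, and $\operatorname{gr}A(q,q')$ has the basis $[q,\gamma q']$, $\gamma\in\Gamma$. In $\operatorname{gr}A$, the composite of $[q,q']$ and $[q',q'']$ is $[q,q'']$ if the lengths add, and is zero otherwise.*

*Proof.* Take the almost complex structure to be the integrable one near the discriminant and near the boundary of the domain. By the integrated maximum principle [AS, Lemma 7.2], all discs stay in the domain.

Consider a family of parallel walls $\varphi+m\in\mathbb Z$. On $L(q,h)$, the function $\varphi(\xi)$ is real only where it equals $\varphi(q)$. So $\arg\sin\pi(\varphi+m)$ has a preferred branch on this Lagrangian.

At an intersection point, $\varphi(\gamma q'-q)$ has the sign of $\varphi(p)$, by convexity and (5.1). The two branches therefore differ by $\pi$ times the number of separating walls in the family, always with the same sign.

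Write $\delta\ell$ for the total length of the inputs minus the length of the output, and split it into weight and root parts. By the argument principle, the intersection numbers of a disc with the weight and root discriminants of $T/W$ are
$$\tfrac12\,\delta\ell_{\rm weight}\qquad\text{and}\qquad\delta\ell_{\rm root}.\tag{5.2}$$
Both are nonnegative, and both vanish exactly when the disc avoids the discriminant. This gives the filtration.

A disc avoiding the discriminant lifts to $V$. Conversely, by the same count, a disc in $V$ for which the lengths add avoids $\Delta$, and so it maps to $X$. The maximum principle keeps both discs in the respective domains.

The products in the associated graded are therefore computed in $V=T^*E$. There, each $[q,q']$ is the continuation element of an isotopy, and continuation elements compose.

The continuation elements of our wrappings in $X$ are the classes $[q,q]$. This is clear for small steps, and follows for the others by composition. They act as the identity on the graded basis, so the assertions pass to the colimit. ∎

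The group $\Gamma$ acts on $E$ through $w\oplus w^*$, which preserves a complex structure. This action lifts to $\mathrm{Spin}^c$. Over $\mathbb C$, we may therefore choose the identifications $L_q\cong L_{\gamma q}$ multiplicatively in $\gamma$.

Classes of length zero identify all base points over the same chamber. We may thus regard the objects of $A$ as chambers. The group $\Lambda^*$ gives $R\subset A(a,a)$, and $\widehat W$ gives isomorphisms $w\colon a\to wa$.

Projection to $G/[G,G]$ grades $A$ by $\pi_1(G)=\widehat W/W_{\rm aff}$. For adjacent chambers $a,b$, a *crossing* $\tau\in A(a,b)$ is a homogeneous lift of $[a,b]$. Since $W_{\rm aff}$ acts simply transitively on alcoves, a crossing is unique for a weight wall. For a root wall with reflection $s$, it is unique modulo $Rs$.

By Proposition 5.1, $A(a,b)$ is free over $R[\kappa_H^{\pm1}]$, with a basis indexed by $w\in\widehat W$. The basis element is a product of crossings along a minimal gallery from $a$ to $w^{-1}b$, followed by $w$.

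## 6. Homological mirror symmetry

### 6.1. Statement of main propositions

**Proposition 6.1.** *Let $a,b$ be adjacent across a wall $H$.*

*(i) For a weight wall, the crossings $\tau\colon a\to b$ and $\tau'\colon b\to a$ commute with $R$, and*
$$\tau'\tau=\pm(1+\epsilon_H\kappa_He^{\varphi}),\qquad\epsilon_H=\pm1.$$
*The signs depend only on the orbit of $H$.*

*(ii) For a root wall, let $\alpha$ increase from $a$ to $b$. There are crossings in the two directions with $\tau'\tau=0$, such that*
$$\tau f-f\tau=c\,e^{j\alpha}\,\frac{s(f)-f}{1-e^\alpha}\,s\qquad(f\in R),$$
*and similarly for $\tau'$. Here $j\in\mathbb Z$, and $c\in\mathbb C^\times$ depends only on the cooriented wall.*

Set $\kappa_H=-\epsilon_H\kappa$. By Proposition 6.1, $R^W[\kappa^{\pm1}]$ is central in $A$. Let $A_{\mathbb K}\supset A$ be the localization at its nonzero elements.

Define the *intertwiners* by $\iota=\tau$ for a weight wall, and by
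$$\iota=\tau-c\,e^{j\alpha}(1-e^\alpha)^{-1}s$$
for a root wall. They commute with $\mathbb K$. Neither $\iota$ nor $c$ depends on the choice of crossing, so both are $\widehat W$-equivariant.

**Proposition 6.2.** *The products of intertwiners along the two minimal galleries between opposite chambers around a face of codimension two are equal.*

### 6.2. Identification of the Floer algebra

We rescale the intertwiners to elements $u_{ab}\in A_{\mathbb K}(a,b)$ with $u_{ba}u_{ab}=1$.

For a weight wall, with $\varphi$ increasing from $a$ to $b$, put
$$u_{ab}=\pm(1-\kappa e^\varphi)^{-1}\tau,\qquad u_{ba}=\tau'.$$

For a root wall, put $u_{ab}=-c^{-1}(1-e^\alpha)\iota$. Then
$$\tau=-c\,(1-e^\alpha)^{-1}(u_{ab}-e^{j\alpha}s).\tag{6.1}$$
Substitute this and its analogue for $\tau'$ into $\tau'\tau=0$. The terms that commute with $\mathbb K$ give $u_{ba}u_{ab}=e^{k\alpha}$ for some integer $k$. Associativity then gives $u_{ab}u_{ba}=e^{k\alpha}$, whereas conjugation by $s$ gives $u_{ab}u_{ba}=e^{-k\alpha}$. Hence $k=0$.

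The rescaling factors depend only on the cooriented walls, so Proposition 6.2 holds for the $u$'s. Since $\mathfrak t_{\mathbb R}$ is simply connected, the product of the $u$'s along any gallery depends only on its ends. We obtain multiplicative, equivariant elements $u_{ab}$ for all pairs of chambers.

The maps
$$\mathbb D\to A_{\mathbb K}(a,b),\qquad fw\mapsto f\,u_{wa,b}\,w,$$
respect composition. They are bijective, by triangularity with respect to the gallery basis. By (6.1), they identify the generators of $B_\kappa$ with the generators of $A$, up to scalars and multiples of $s$. Thus
$$A\cong B_\kappa.\tag{6.2}$$
In particular, $B_\kappa$ is free over $R[\kappa^{\pm1}]$.

Set $\kappa=1$, which determines $\mathsf b$. The generators in Proposition 4.2 are among the objects of $A$, and $A$ is concentrated in degree zero. Therefore $\mathcal W(X;\mathsf b)\simeq\mathrm{Perf}(B)$.

### 6.3. The algebra $B$ is a crepant resolution

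Let $Z_\kappa$ be the ring of the family of Coulomb branches in which every flavour parameter equals $\kappa$. It satisfies (C1)–(C3), with weight divisors $\kappa e^{\varphi_i}=1$. Its specialization at $\kappa=1$ is $Z=\mathbb C[X_0]$.

Put $\widetilde Z=R\otimes_{R^W}Z_\kappa\subset\mathbb K[\Lambda]$. It is cut out by the same conditions, without taking invariants. For a chamber $a$, let $P_a\subset\mathbb K[\Lambda]$ be obtained by replacing each exponent $\max(0,-\varphi_i(\lambda))$ with
$$\max\big(0,\ \lfloor\varphi_i+m_i\rfloor|_a-\varphi_i(\lambda)\big).$$
Each $P_a$ is a finite $Z_\kappa$-module. For a chamber $a_0$ adjacent to the origin, $P_{a_0}=\widetilde Z$.

The algebra $\mathbb D$ acts faithfully on $\mathbb K[\Lambda]$, and each generator of $B_\kappa(a,b)$ maps $P_a$ to $P_b$. For the root generators, this holds because the reflection acts trivially modulo $f$ on the ring in (C3).

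Conversely, $\widetilde Z\subset B_\kappa(a,a)$. By freeness, it suffices to check this in codimension one on the base.

- Translate by $\lambda$ and return to $a$ along a minimal gallery. This gives $y^\lambda$ times exactly the factor required in (C2).
- At a root divisor the weight factors are invertible. The generators for the walls $\alpha=0$ and $\alpha=1$ then differ by a unit times $(y^{\alpha^\vee}-1)/(1-e^\alpha)$.

Hence $Z_\kappa$ is central in $B_\kappa$. Moreover, $B_\kappa$ is finite over it, because $B_\kappa(a,b)\subset\operatorname{Hom}_{Z_\kappa}(P_a,P_b)$.

No weight wall passes through the origin, so $W\subset B_\kappa(a_0,a_0)$. Let $e$ be the averaging idempotent. An element of $eB_\kappa e$ lies in $\mathbb K[\Lambda]^We$, and it sends $1$ into $P_{a_0}$. Thus $eB_\kappa e=Z_\kappa$.

At $\kappa=1$, we find that $B$ is finite over $Z=eBe$. It is torsion free over $R^W$, and generically it is a matrix algebra over $\mathbb C(T)\rtimes\widehat W$. So $B$ is a prime order with centre $Z$.

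By (W1), $B$ is smooth and Calabi–Yau of dimension $2n=\dim Z$. All its simple modules therefore have projective dimension $2n$. We apply the structure theory of such orders [SV, §2]. It says that $Z$ is normal, that $B$ is Cohen–Macaulay and hereditary in codimension one, and that the rigid dualizing complex of $B$ is $\omega_B[2n]$, where
$$\omega_B=\operatorname{Hom}_Z(B,\omega_Z)=\Big(\omega_Z\otimes\prod P^{\,1-e_P}\Big)^{**}.$$
Here $P$ runs over the radicals at height one primes, and $e_P$ is the ramification index.

The Calabi–Yau property says that $\omega_B\cong B$ as bimodules. Multiplying by $e$ on both sides gives $\omega_Z\cong Z$. The formula then forces all $e_P=1$, so $B$ is Azumaya in codimension one. By reflexivity,
$$B=\operatorname{End}_Z(Be).$$
This is a noncommutative crepant resolution in the sense of [VdB].

If $Z$ is regular, the Cohen–Macaulay module $Be$ is projective, and $B$ is Morita equivalent to $Z$. This proves Theorem 1.2, given the two main propositions.

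## 7. Proof of the main propositions

Both proofs use the wrappings $h=th_0$, with a bounded number of times separated by definite amounts. The base points lie within distance $d$ of a point $z$. We take $d$ small and $\hbar\ll d$.

All inputs then have displacement $O(d)$. By the action inequality, so do all outputs. Consequently, the elements of $\Gamma$ that occur lie in $\Lambda^*\rtimes W_z$, where $W_z\subset\widehat W$ is the stabilizer of $z$.

### 7.1. Proof of Proposition 6.1

*Step 1: localization.* Consider a disc that is holomorphic for the integrable structure. On our Lagrangians, the Liouville form is a function times $d\Phi_0$, because $h$ is radial. By the maximum principle and the Hopf lemma, $\Phi_0$ attains its maximum on the disc at a corner. Hence $|p|=O(d)$ on the boundary, where the Lagrangians are the affine planes $q+(t-i)E$.

The boundary thus projects to a small neighbourhood of $z$. Since $T/W$ is Stein, so does the whole disc. By Gromov compactness, this persists under small perturbations.

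We may therefore count in the chart (2.1) for $F=H$. There the boundary conditions are products, and the flat factor contributes one regular triangle. Translation along $H$ preserves the problem, so the counts depend only on the cooriented wall.

*Step 2: a weight wall.* Crossings are unique, so they commute with $R$.

A triangle contributing to $\tau'\tau$ projects to the flat triangle in the complex line normal to $H$. It meets $H$ once, transversely. By (C2), the functions $y^\lambda$ have order $\mu(\lambda)$ at that point, where $\mu=0$ or $\mu=\varphi$.

For either choice, remove the logarithmic singularity from $\zeta$. What remains is an inhomogeneous linear Riemann–Hilbert problem. Its homogeneous part is the linearization at a constant triangle of index zero, which is invertible.

There are thus exactly two triangles, and both are regular. They contribute $\pm1$ and $\pm\kappa_He^{\varphi}$; this fixes our sign convention for identifying $\Lambda^*$ with characters. This proves (i).

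*Step 3: a root wall.* Write $H=\{\alpha=k\}$, and use base points with the same $\theta$. By (C3), the function
$$P=\frac{\sin^2\pi\alpha^\vee(\zeta)}{(\alpha(\xi)-k)^2}$$
is holomorphic on the chart. It has no zeros on the affine planes. We keep the complex structure integrable near its zero set.

Let $\ell'$ count the hyperplanes $\alpha^\vee(\theta)\in\mathbb Z$ separating the two base points of a generator. As in (5.2), $P$ has $\delta\ell'-\delta\ell$ zeros on a disc. Hence
$$\delta\ell'\ge\delta\ell.\tag{7.1}$$
Also, the functions $y^\lambda$ with $\alpha(\lambda)=0$ are units on the chart. So the component of the $\Lambda^*$-degree parallel to $H$ is conserved.

Let $\tau,\tau'$ be the generators crossing $H$ with $\ell'=0$. By (7.1), products whose inputs have $\ell'=0$ have no terms of lower length. This has three consequences:

- The elements $\tau,\tau'$ are preserved by continuation.
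- They commute with $e^\mu$ whenever $\alpha^\vee(\mu)=0$.
- We have $\tau'\tau=0$, since every possible output has length at most one.

Since $\alpha^\vee$ is primitive, there is $\mu$ with $\alpha^\vee(\mu)=1$. In the two products of $\tau$ with $e^\mu$, the inputs have total $\ell=\ell'=1$. By (7.1), a term of lower length has $\ell=\ell'=0$.

Together with the conservation law, this leaves a single possible generator, of the form $e^{\mu+j'\alpha}s$. So $\tau e^\mu-e^\mu\tau$ is a constant multiple of it. The Leibniz rule gives the formula in (ii), with some $c\in\mathbb C$.

*Step 4: $c\neq0$.* By Step 1, up to a covering and a rescaling of $\xi$, the count defining $c$ is the one for either wall of the theory $(SL_2,0)$. Suppose that it vanishes.

For that theory, $A(a,a)$ is then generated by $R$ and two elements $\sigma_0,\sigma_1$, with
$$\sigma_if=s(f)\sigma_i,\qquad\sigma_i^2=0.$$
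It is free over $R$ on the alternating words in the $\sigma_i$. The nonsplit sequence
$$0\to A\sigma_0\to A\to A\sigma_0\to0$$
shows that it has infinite global dimension. This contradicts Proposition 4.2 and the homological smoothness in (W1). ∎

### 7.2. Proof of Proposition 6.2

Let $m$ walls pass through $z$. For $j\le m$, let $S_j$ be the span of the products of at most $j$ crossings of these walls, multiplied by elements of $R[\kappa^{\pm1}]\rtimes W_z$. This space does not depend on the choice of crossings.

We claim that a Floer generator of length $j$ and displacement $O(d)$ lies in $S_j$. By Proposition 5.1, it agrees up to terms of smaller length with a product of $j$ crossings and an element of $\Lambda^*\rtimes W_z$. Subdivide the wrapping time, and compute this product with the Hamiltonians $th_0$. By the action inequality, the terms of smaller length again have displacement $O(d)$. The claim follows by induction on $j$. There are at most $m$ steps, so the implied constants stay bounded.

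The same argument now has two consequences. A nonminimal product of $j$ crossings lies in $S_{j-1}$. Two minimal products with the same ends agree modulo $S_{j-1}$.

Hence the difference of the two products of intertwiners lies in $\mathbb K\,S_{m-1}$. This space is spanned by elements of the gallery basis indexed by $w\in W_z\setminus\{1\}$, because $w=1$ has length $m$.

If the difference were nonzero, its term of top length would twist $\mathbb K$ by nontrivial elements of $W_z$. But $W_z$ acts faithfully on $\mathbb K$, and the difference commutes with $\mathbb K$. So the difference is zero. ∎
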